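# Parameterized Complexity of Vertex Deletion to Chordal Graphs: A Single-Exponential Algorithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** The problem CHORDAL VERTEX DELETION (ChVD) asks whether a graph can be made chordal by deleting at most $k$ vertices. We give a deterministic algorithm with running time $2^{O(k)}\cdot n^{O(1)}$. This improves on the $2^{O(k\log k)}\cdot n^{O(1)}$-time algorithm of Cao and Marx and settles the question of whether ChVD can be solved in single-exponential time. The algorithm also handles vertex weights. Its main step shows that the minimal solutions with at most $k$ vertices meet any fixed clique in at most $56^k$ different sets. We prove this with a potential function resembling one that Baumann, Pfretzschner, and Rutter used for vertex splitting.

Finally, we compute a minimum solution in time $2^{O(\tau)}\cdot n^{O(1)}$, where $\tau$ is the chordal-treewidth of the graph. This parameter is bounded by both the treewidth and the size of a minimum solution.

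## 1 Introduction

Many problems that are hard in general, such as coloring and finding a maximum independent set, are easy on chordal graphs, the graphs without induced cycles of length at least 4. This makes it worthwhile to bring a given graph into this class with few changes. We consider the following problem.

> **CHORDAL VERTEX DELETION (ChVD)**
> **Input:** An undirected graph $G$ and a non-negative integer $k$.
> **Question:** Is there a set $S\subseteq V(G)$ with $|S|\le k$ such that $G-S$ is chordal?

The problem is NP-complete [18], and subdividing every edge shows that it contains FEEDBACK VERTEX SET. Marx [20] proved that ChVD is fixed-parameter tractable. Cao and Marx [7] later gave an algorithm with running time $2^{O(k\log k)}\cdot n^{O(1)}$, which to our knowledge is the best bound known. Jansen and Pilipczuk [16] found a polynomial kernel, and Agrawal et al. [2] reduced its size.

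The deletion problems for forests [12] and for interval graphs [6] can both be solved in time $2^{O(k)}\cdot n^{O(1)}$. For ChVD, the existence of such an algorithm has remained open. Włodarczyk [22] obtained a single-exponential algorithm for the parameter treewidth. This does not answer the question, since a chordal graph can contain arbitrarily large cliques.

Baumann, Pfretzschner, and Rutter [3] studied how to reach pathwidth at most 1 by splitting or exploding vertices. They assign to every vertex a *potential* that measures how much the graph branches there. If the total potential is large compared to $k$, then an operation is forced or the instance can be rejected. If it is small, then the graph essentially consists of few branching vertices joined by paths, which can be handled directly. Vertex degrees carry no such information for ChVD, again because of large cliques. We establish a similar dichotomy in a partial order that describes how the graph looks from one fixed clique.

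We obtain three results. First, in Section 3, we show that the minimal solutions of size at most $k$ meet a given clique in at most $56^k$ ways, and we list these intersections efficiently. The bound holds in every graph and does not depend on the size of the clique.

Second, in Section 4, we use these lists in a dynamic program and solve ChVD in time $2^{O(k)}\cdot n^{O(1)}$, also with vertex weights.

Finally, in Section 5, we consider chordal-treewidth $\tau$, an instance of the $\mathcal H$-treewidth of Eiben et al. [9]. Jansen, de Kroon, and Włodarczyk [14] solve ChVD in time $2^{O(\tau^2)}\cdot n^{O(1)}$ if a suitable decomposition is given. We achieve $2^{O(\tau)}\cdot n^{O(1)}$ without this assumption, which extends both our second result and Włodarczyk's bound for unweighted graphs.

Several further ideas come from earlier work. Marx [20] compares the vertices of a large clique by how far they reach into the rest of the graph. Branching Rule 2 is a deterministic relative of the degree-based sampling of Becker et al. [4]. The gluing criterion in Section 4.1 is a version of Włodarczyk's matroid criterion [22]; we prove it in a form that suits large separators. Section 4.2 uses representative families [5, 10, 19] and iterative compression [21].

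## 2 Preliminaries

All graphs are finite and simple, and $n$ denotes the number of vertices. We assume $k\le n$. Cliques may be empty. A vertex is *simplicial* if its neighborhood is a clique. A *hole* is an induced cycle of length at least 4.

A set $S$ is a *deletion set* of $G$ if $G-S$ is chordal. It is *minimal* if no proper subset is a deletion set. If $S$ is minimal, then for every $v\in S$ some hole meets $S$ exactly in $v$. Moreover, for every $D\subseteq S$, the set $S\setminus D$ is a minimal deletion set of $G-D$.

We add edge sets by symmetric difference. For an edge set $F$, let $\partial F$ be the set of vertices incident to an odd number of edges of $F$. We call $F$ *even* if $\partial F=\emptyset$. A vertex set $O$ equals $\partial F$ for some $F\subseteq E(G)$ if and only if every component of $G$ contains an even number of vertices of $O$.

We use several characterizations of chordal graphs. The last one is related to work of Abrishami et al. [1] on locally chordal graphs.

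**Proposition 1.** *The following conditions on a graph $G$ are equivalent.*

- *(a) $G$ is chordal.*
- *(b) $G$ has a tree decomposition whose bags are cliques.*
- *(c) Every non-complete induced subgraph of $G$ has two non-adjacent simplicial vertices.*
- *(d) Every neighborhood induces a chordal graph, and every even edge set is a sum of triangles.*

*Proof.* The equivalence of (a), (b), and (c) is classical [8, 11], and the decomposition in (b) can be computed in polynomial time. Condition (a) implies (d), because an even edge set is a sum of cycles and a cycle with a chord is the sum of two shorter cycles.

Suppose that (d) holds and that $Z$ is a hole. Write $E(Z)$ as a sum of triangles such that the set $U$ of vertices they use is as small as possible. Since $V(Z)$ contains no triangle, there is a vertex $v\in U\setminus V(Z)$. Every edge at $v$ lies in an even number of the triangles. The triangles containing $v$ therefore sum to an even edge set of $G[N(v)\cap U]$. This graph is chordal, so the same edge set is a sum of triangles within $N(v)\cap U$. Using these triangles instead removes $v$ from $U$, a contradiction. ∎

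Our forbidden substructure is defined relative to a clique $K$. A *valley* is a vertex set $P\cup\{a,a',v,v'\}$ such that

- $P\subseteq V(G)\setminus K$ induces a connected graph,
- $a,a'\notin K\cup P$ are distinct and non-adjacent, and both have a neighbor in $P$, and
- $v\in N(a)\cap K$ and $v'\in N(a')\cap K$ have no neighbor in $P$.

We allow $v=v'$. Every valley contains a hole, formed by a shortest $a$–$a'$ path through $P$ and a shortest $a$–$a'$ path through $\{v,v'\}$. Hence every deletion set meets every valley.

## 3 Enumerating the Deleted Vertices of a Clique

Let $K$ be a clique of $G$. A *trace* of $(G,K,k)$ is a set $S\cap K$, where $S$ is a minimal deletion set with $|S|\le k$. In this section, we use a bounded search tree to compute a small family that contains all traces.

For $k=0$, we return $\{\emptyset\}$, so assume $k\ge1$. To *branch on* a vertex set $D$ means to recurse on $(G-D,\,K\setminus D,\,k-|D|)$ and to add $D\cap K$ to every set that is returned. A branching rule is *safe* if every deletion set with at most $k$ vertices contains one of the sets on which the rule branches. A safe rule loses no trace. Our first rule is clearly safe.

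**Branching Rule 1.** *If $G$ has a hole of length 4, branch on $\{u\}$ for each of its four vertices $u$.*

### 3.1 Plateaus and Their Potential

From now on, $G$ has no hole of length 4. The *level* of a vertex $u\notin K$ is the set $h(u):=N(u)\cap K$. The levels of adjacent vertices $u,u'\notin K$ are comparable by inclusion. Otherwise, $u$ and $u'$ would form a hole of length 4 with a vertex of $h(u')\setminus h(u)$ and a vertex of $h(u)\setminus h(u')$.

A *plateau* is a maximal connected subset $\Pi$ of $V(G)\setminus K$ whose vertices all have the same level $h(\Pi)$. The plateaus partition $V(G)\setminus K$. An *exit* of $\Pi$ is a vertex $a\notin K$ that has a neighbor in $\Pi$ and satisfies $h(a)\supsetneq h(\Pi)$. A plateau is *critical* if it has two non-adjacent exits.

Let $\prec$ be the transitive closure of the relation that holds between $\Pi$ and $\Pi'$ if $\Pi'$ contains an exit of $\Pi$. Levels strictly increase along $\prec$, so it is a strict partial order. As usual, $\Pi'$ is a *cover* of $\Pi$ if $\Pi\prec\Pi'$ and no plateau lies strictly between them.

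The *potential* $\mu(\Pi)$ is the number of covers of $\Pi$ if $\Pi$ is critical, and 0 otherwise. The *global potential* $\mu(G,K)$ is the sum of the potentials of all plateaus. It can be computed in polynomial time.

For example, let $G$ be a long cycle and let $K$ be one of its edges. The two neighbors of $K$ form one plateau each. The path between them is a critical plateau with two covers, so $\mu(G,K)=2$.

**Lemma 1.** *Let $\Pi_1,\dots,\Pi_d$ be the covers of a plateau $\Pi$. Then $\Pi$ has pairwise non-adjacent exits $a_1\in\Pi_1,\dots,a_d\in\Pi_d$. In particular, a non-critical plateau has at most one cover.*

*Proof.* By the definition of $\prec$, every cover $\Pi_i$ contains an exit $a_i$ of $\Pi$. Suppose that $a_i$ and $a_j$ are adjacent. Their levels are comparable, and they differ because $\Pi_i\ne\Pi_j$. If $h(a_i)\subsetneq h(a_j)$, say, then $a_j$ is an exit of $\Pi_i$. This gives $\Pi\prec\Pi_i\prec\Pi_j$, so $\Pi_j$ is not a cover. ∎

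### 3.2 Large Potential

We first show that a large potential yields many valleys that are almost disjoint.

**Lemma 2.** *In polynomial time, we can compute $M\ge\mu(G,K)/3$ valleys and mark at most five vertices in each, such that no vertex is an unmarked vertex of two valleys.*

*Proof.* Let $\Pi$ be a critical plateau with $d$ covers. If $d\le3$, choose two non-adjacent exits of $\Pi$. Otherwise, choose $2\lfloor d/2\rfloor$ pairwise non-adjacent exits by Lemma 1. In both cases, we have at least $2d/3$ exits.

Fix a neighbor in $\Pi$ for every chosen exit, and fix a rooted spanning tree of $G[\Pi]$. Group the exits into pairs. Every pair determines the tree path between its two fixed neighbors, which may be a single vertex. If two of these paths share an edge, we regroup their four exits by pairing the two on each side of that edge. This decreases the total length of the paths. After polynomially many such steps, the paths are edge-disjoint.

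For a pair $a,a'$ with path $P$, choose $v\in h(a)\setminus h(\Pi)$ and $v'\in h(a')\setminus h(\Pi)$. Then $V(P)\cup\{a,a',v,v'\}$ is a valley. Mark $a,a',v,v'$ and the vertex of $P$ closest to the root.

Every unmarked vertex of this valley lies in $\Pi$, and the tree edge to its parent belongs to $P$. Since the paths are edge-disjoint and the plateaus are disjoint, it is not an unmarked vertex of any other valley. ∎

Let $m(u)$ be the number of these valleys in which the vertex $u$ is marked. Sort the vertices as $u_1,\dots,u_n$ by non-increasing value of $m$.

**Branching Rule 2.** *If $\mu(G,K)\ge6k$, then for every $i\in\{1,\dots,k\}$, branch on every set of $i$ vertices among the first $\min(10i,n)$ vertices of this order.*

*Proof of Safeness.* Let $S$ be a deletion set with $|S|\le k$. We have $M\ge2k$, and $S$ meets all $M$ valleys. By Lemma 2, it contains an unmarked vertex of at most $k$ of them. It therefore contains a marked vertex of at least $M/2$ valleys, which gives

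$$\sum_{u\in S}m(u)\;\ge\;\frac M2\;\ge\;\frac1{10}\sum_{u\in V(G)}m(u).$$

Let $s_j:=|S\cap\{u_1,\dots,u_j\}|$ and $m(u_{n+1}):=0$. Summation by parts turns the inequality into

$$\sum_{j=1}^n\bigl(m(u_j)-m(u_{j+1})\bigr)\Bigl(s_j-\frac j{10}\Bigr)\;\ge\;0.$$

The first factors are non-negative and not all zero. Hence $s_j\ge j/10$ for some $j$. For $i:=\lceil j/10\rceil$, we get $1\le i\le s_j\le k$ and $j\le10i$. Thus $S$ contains one of the sets on which the rule branches. ∎

### 3.3 Small Potential

If the potential is small, we can describe all traces directly. The following lemma shows that a minimal deletion set only removes a vertex of $K$ together with the whole difference between two levels, the lower of which belongs to a critical plateau.

**Lemma 3.** *Let $S$ be a minimal deletion set and let $v\in S\cap K$. There are plateaus $\Pi\prec\Pi'$ such that $\Pi$ is critical and $v\in h(\Pi')\setminus h(\Pi)\subseteq S$.*

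*Proof.* Let $Z$ be a hole that meets $S$ exactly in $v$. It meets $K$ in one vertex or in two consecutive vertices. Hence $Z-K$ is an induced path $p_1,\dots,p_r$, and this path avoids $S$. Since $Z$ has length at least 5, we have $r\ge3$. Let $v_1$ and $v_r$ be the neighbors of $p_1$ and $p_r$ in $V(Z)\cap K$; they may coincide.

For $1\le i<r$, we call step $i$ *falling* if $h(p_i)\supsetneq h(p_{i+1})$ and *rising* if $h(p_i)\subsetneq h(p_{i+1})$. In all other steps, the two levels are equal. Since $v_1\in h(p_1)\setminus h(p_2)$, the first step is falling. Symmetrically, the last step is rising. We call step $i$ *intact* if $h(p_i)\setminus S\ne h(p_{i+1})\setminus S$.

We claim that no intact falling step precedes an intact rising step. Otherwise, choose such steps $i<j$ with $j-i$ minimum. No step between them is intact, so

$$h(p_{i+1})\setminus S=\dots=h(p_j)\setminus S.$$

Choose $u\in h(p_i)\setminus(h(p_{i+1})\cup S)$ and $u'\in h(p_{j+1})\setminus(h(p_j)\cup S)$. Neither has a neighbor in $P:=\{p_{i+1},\dots,p_j\}$, and $p_i$ is not adjacent to $p_{j+1}$. Thus $P\cup\{p_i,p_{j+1},u,u'\}$ is a valley that avoids $S$, a contradiction.

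An intact step before the first rising step is falling and precedes all rising steps. An intact step after the last falling step is rising. By the claim, steps of these two kinds cannot both exist. After possibly reversing the path, we may therefore assume that no step before the first rising step $j$ is intact. In particular, step 1 is not intact, so $v_1\in S$ and hence $v_1=v$. We obtain

$$h(p_1)\supsetneq h(p_2)\supseteq\dots\supseteq h(p_j)\qquad\text{and}\qquad v\in h(p_1)\setminus h(p_j)\subseteq S.\tag{1}$$

Let $\Pi$ and $\Pi'$ be the plateaus containing $p_j$ and $p_1$, respectively. For every $i<j$, the vertex $p_i$ lies in the plateau of $p_{i+1}$ or is one of its exits. Hence $\Pi\prec\Pi'$. If $i$ is the last falling step before $j$, then $p_{i+1},\dots,p_j\in\Pi$, and $p_i$ and $p_{j+1}$ are non-adjacent exits of $\Pi$. Thus $\Pi$ is critical. ∎

By Lemma 1, the order $\prec$ can only branch upwards at critical plateaus. This lets us arrange the differences from Lemma 3 into few lists.

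**Lemma 4.** *In polynomial time, we can compute $\mu(G,K)$ lists of vertices of $K$ such that, for every minimal deletion set $S$, the set $S\cap K$ is a union of prefixes of these lists.*

*Proof.* We create one list for every critical plateau $\Pi_0$ and every cover $\Pi_1$ of $\Pi_0$. For $i=1,2,\dots$, as long as $\Pi_i$ is non-critical and has a cover, let $\Pi_{i+1}$ be its unique cover. The list contains the vertices of $h(\Pi_1)\setminus h(\Pi_0)$, followed by those of $h(\Pi_2)\setminus h(\Pi_1)$, and so on. Every set $h(\Pi_i)\setminus h(\Pi_0)$ is thus a prefix.

Let $v\in S\cap K$, and take $\Pi\prec\Pi'$ from Lemma 3. Choose a sequence of plateaus from $\Pi$ to $\Pi'$ in which each member is a cover of the previous one. Let $\Pi^+$ be the first member whose level contains $v$. Let $\Pi^-$ be the last critical member before $\Pi^+$; it exists because $\Pi$ is critical and $v\notin h(\Pi)$.

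All members strictly between $\Pi^-$ and $\Pi^+$ are non-critical. Hence $h(\Pi^+)\setminus h(\Pi^-)$ is a prefix of one of the lists created for $\Pi^-$. This prefix contains $v$ and is a subset of $h(\Pi')\setminus h(\Pi)\subseteq S$. ∎

**Lemma 5.** *Given $\ell$ lists, we can compute a family of at most $\binom{\ell+k}{k}$ sets that contains every union of prefixes with at most $k$ elements, using polynomial time per set.*

*Proof.* Enumerate all tuples $(n_1,\dots,n_\ell)$ of non-negative integers with sum at most $k$. For each tuple, start with the empty set. For $i=1,\dots,\ell$, add the first $n_i$ elements of list $i$ that are not yet in the set, or all of them if there are fewer. A union of prefixes is produced by the tuple in which $n_i$ counts the new elements contributed by its longest prefix of list $i$. ∎

**Theorem 1.** *Given a graph $G$, a clique $K$, and an integer $k$, we can compute in time $56^k\cdot n^{O(1)}$ a family of at most $56^k$ sets that contains $S\cap K$ for every minimal deletion set $S$ with $|S|\le k$.*

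*Proof.* For $k\ge1$, we apply Branching Rule 1 if possible, and otherwise Branching Rule 2 if possible. If neither applies, then $\mu(G,K)<6k$, and we return the family given by Lemmas 4 and 5. The output contains all traces because both rules are safe.

We bound its size, counted with repetitions, by induction on $k$. Branching Rule 1 yields at most $4\cdot56^{k-1}$ sets. Since $\binom{10i}{i}\le(10e)^i\le28^i$, Branching Rule 2 yields at most

$$\sum_{i=1}^k28^i\cdot56^{k-i}\le56^k$$

sets. In the remaining case, we get at most $\binom{7k}{k}\le(7e)^k\le20^k$ sets. The search tree has depth at most $k$, and we spend polynomial time per branch and per returned set. ∎

The bound is tight up to the base. Take a clique on $2k$ vertices, group them into $k$ pairs, and join each pair by a new path of length 4. The resulting graph has exactly $k$ holes, which are disjoint, and there are $3^k$ traces.

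## 4 A Single-Exponential Algorithm for Chordal Vertex Deletion

We now run a dynamic program on a tree decomposition in which every bag consists of a clique and $O(k)$ further vertices. Theorem 1 tells us which vertices of a bag may be deleted. It remains to bound the number of partial solutions that we keep for each such choice.

### 4.1 Gluing Chordal Graphs

For a clique $Q$ of a graph $H$, the *link* $L(H,Q)$ is the subgraph induced by the vertices outside $Q$ that are adjacent to all of $Q$. In particular, $L(H,\emptyset)=H$.

Let $G_0$ be a chordal graph. For every clique $Q$ of $G_0$, let $W_Q$ consist of all sets that contain an even number of components of $L(G_0,Q)$. With symmetric difference as addition, this is a vector space over $\mathbb F_2$. It is non-zero only if the link has at least two components. We define $W(G_0):=\bigoplus_QW_Q$.

**Lemma 6.** *If the chordal graph $G_0$ consists of a clique and at most $b$ further vertices, then $\dim W(G_0)\le b$. The cliques $Q$ with $W_Q\ne\{0\}$ can be found in polynomial time.*

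*Proof.* In a complete graph, every link is complete or empty, so the dimension is 0. Otherwise, Proposition 1(c) gives a simplicial vertex $v$ outside the given clique. We compare the links of $G_0$ with those of $G_0-v$.

If $v\in Q$, then the link of $Q$ is complete or empty. Now let $v\notin Q$. If $Q\not\subseteq N(v)$, then the link is the same in both graphs. If $Q\subsetneq N(v)$, then $v$ is attached to the non-empty clique $N(v)\setminus Q$ of the link, which does not change the number of components. Only for $Q=N(v)$ does the link gain a component. Both claims follow by induction on $b$. ∎

Let $G_1$ contain $G_0$ as an induced subgraph. Let $\sigma_Q(G_1)$ be the subspace of all $z\in W_Q$ such that every component of $L(G_1,Q)$ contains an even number of members of $z$. The *signature* of $G_1$ is the subspace $\sigma(G_1):=\bigoplus_Q\sigma_Q(G_1)$ of $W(G_0)$. By Lemma 6, it can be computed in polynomial time.

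**Lemma 7.** *Let $G_1$ and $G_2$ be chordal induced subgraphs of $G$ that together contain all vertices and edges of $G$, and let $G_0$ be their intersection. Then $G$ is chordal if and only if $\sigma(G_1)\cap\sigma(G_2)=\{0\}$.*

*Proof.* For a clique $Q$ of $G_0$, we write $L:=L(G,Q)$ and $L_i:=L(G_i,Q)$. Then $L$ is the union of $L_1$ and $L_2$, their intersection is $L_0$, and every triangle of $L$ lies in $L_1$ or in $L_2$.

Suppose first that $G$ is chordal and that $z\in\sigma_Q(G_1)\cap\sigma_Q(G_2)$ for some $Q$. Let $O$ contain one vertex of every component in $z$. For $i\in\{1,2\}$, there is a set $F_i\subseteq E(L_i)$ with $\partial F_i=O$. The set $F_1+F_2$ is even, and hence it is a sum of triangles of the chordal graph $L$. We can therefore write $F_1+F_2=F_1'+F_2'$ with even sets $F_i'\subseteq E(L_i)$. Now $F_1+F_1'=F_2+F_2'$ is an edge set of $L_0$, and $\partial(F_1+F_1')=O$. Thus every component of $L_0$ contains an even number of vertices of $O$, which means that $z$ is empty.

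Conversely, suppose that $G$ is not chordal. Choose a clique $Q$ of $G_0$ that is inclusion-maximal such that $L$ is not chordal. It exists because the empty clique has this property. Every neighborhood in $L$ induces a chordal graph. For a vertex of $G_0$, this follows from the maximality of $Q$. For any other vertex, the neighborhood lies in $G_1$ or in $G_2$. By Proposition 1(d), some even set $F\subseteq E(L)$ is not a sum of triangles of $L$.

Write $F=F_1+F_2$ with $F_i\subseteq E(L_i)$. The set $O:=\partial F_1=\partial F_2$ lies in $L_0$. Let $z$ be the set of components of $L_0$ that contain an odd number of vertices of $O$. Every component of $L_1$ and of $L_2$ contains an even number of vertices of $O$, so $z\in\sigma_Q(G_1)\cap\sigma_Q(G_2)$.

If $z$ were empty, we would have $O=\partial F_0$ for some $F_0\subseteq E(L_0)$. Then $F_1+F_0$ and $F_2+F_0$ would be even edge sets of the chordal graphs $L_1$ and $L_2$, and their sum $F$ would be a sum of triangles. Hence $z$ is non-zero. ∎

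We encode a signature with basis $z_1,\dots,z_d$ by the vector $\xi(G_1):=z_1\wedge\dots\wedge z_d$ in the exterior algebra of $W(G_0)$, where the empty product is 1. Its coordinates are the $d\times d$ minors of the basis matrix. A wedge product of vectors is non-zero exactly if they are linearly independent. In the situation of Lemma 7, we thus have

$$G\text{ is chordal}\iff\xi(G_1)\wedge\xi(G_2)\ne0.\tag{2}$$

In the situation of Lemma 6, the exterior algebra has dimension at most $2^b$.

### 4.2 Dynamic Program

Let the vertices of $G$ have non-negative integer weights. We call a deletion set *optimal* if it has at most $k$ vertices, has minimum weight among all such deletion sets, and subject to this has minimum size. Every optimal deletion set is minimal.

**Lemma 8.** *Suppose that we are given a tree decomposition of $G$ in which every bag $B_t$ is specified as a clique together with at most $b$ further vertices. Suppose that we are also given, for every node $t$, a family $\mathcal A_t$ of at most $N$ subsets of $B_t$ that contains $S\cap B_t$ for every optimal deletion set $S$. Then we can find an optimal deletion set, or report that none exists, in time polynomial in $N$, $2^b$, and the input size.*

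To prove the lemma, we root the tree and duplicate nodes until every node has at most two children. Let $V_t$ be the union of the bags in the subtree of $t$. A *partial solution* at $t$ is a set $R\subseteq V_t$ such that $|R|\le k$, $R\cap B_t\in\mathcal A_t$, and $G[V_t\setminus R]$ is chordal.

A family of partial solutions at $t$ is *complete* if, for every optimal deletion set $S$, it contains a set $R$ such that $R\cap B_t=S\cap B_t$ and $R\cup(S\setminus V_t)$ is again optimal. The following rule keeps such families small.

**Reduction Rule 1.** *Group the partial solutions $R$ of a family by $R\cap B_t$ and $|R|$. For a group with $R\cap B_t=A$, compute the vectors $\xi_R:=\xi(G[V_t\setminus R])$ with respect to $G_0:=G[B_t\setminus A]$. Scan the group by non-decreasing weight, and keep $R$ only if $\xi_R$ is not in the span of the vectors kept so far.*

*Proof of Safeness.* We show that a complete family remains complete. Suppose that $R$ is discarded and that $R\cup Y$ is optimal, where $Y\cap V_t=\emptyset$. Let $G_2:=G-(V_t\setminus B_t)-A-Y$. This graph is chordal, and gluing it to $G[V_t\setminus R]$ along $G_0$ gives the chordal graph $G-(R\cup Y)$. By (2), we have $\xi_R\wedge\xi(G_2)\ne0$.

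The vector $\xi_R$ is a sum of vectors $\xi_{R'}$, where each $R'$ is a kept member of the same group that is not heavier than $R$. One of them satisfies $\xi_{R'}\wedge\xi(G_2)\ne0$. By (2), the set $R'\cup Y$ is a deletion set. It has the same size as $R\cup Y$ and no greater weight, so it is optimal. ∎

*Proof of Lemma 8.* We compute a complete family $\mathcal R_t$ for every node $t$, starting at the leaves. Let $t$ have children $t_1$ and $t_2$; missing children are simply omitted below. We collect all partial solutions at $t$ of the form $A\cup R_1\cup R_2$, where $A\in\mathcal A_t$ and $R_i\in\mathcal R_{t_i}$.

To see that this family is complete, let $S$ be optimal. There is a set $R_1\in\mathcal R_{t_1}$ such that $S':=R_1\cup(S\setminus V_{t_1})$ is optimal and differs from $S$ only within $V_{t_1}\setminus B_{t_1}$. Likewise, there is a set $R_2\in\mathcal R_{t_2}$ such that $S'':=R_2\cup(S'\setminus V_{t_2})$ is optimal and differs from $S'$ only within $V_{t_2}\setminus B_{t_2}$. Each of these two regions is disjoint from $B_t$ and from the bags in the subtree of the other child. Hence $S''\cap B_t=S\cap B_t\in\mathcal A_t$, and

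$$S''\cap V_t=(S\cap B_t)\cup R_1\cup R_2$$

is one of the collected sets. Moreover, $S''\setminus V_t=S\setminus V_t$, as required.

We obtain $\mathcal R_t$ by applying Reduction Rule 1. At most $2^b$ sets remain in each group, so $|\mathcal R_t|\le(k+1)\cdot N\cdot2^b$, and the time bound follows. At the root, every partial solution is a deletion set of $G$ with at most $k$ vertices. By completeness, one of them is optimal unless no such deletion set exists. ∎

**Theorem 2.** *The problem CHORDAL VERTEX DELETION can be solved deterministically in time $2^{O(k)}\cdot n^{O(1)}$. Given non-negative integer vertex weights, we can find a deletion set of minimum weight among those with at most $k$ vertices in time $2^{O(k)}$ times a polynomial in the input size.*

*Proof.* Suppose first that we know a deletion set $X$ with $|X|\le k+1$. By Proposition 1(b), we can compute a tree decomposition of $G-X$ whose bags $K_t$ are cliques. The bags $B_t:=K_t\cup X$ form a tree decomposition of $G$.

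For every node $t$, apply Theorem 1 to $(G,K_t,k)$, and let $\mathcal A_t$ consist of all unions of a returned set with a subset of $X$. Since optimal deletion sets are minimal, Lemma 8 applies with $b=k+1$ and $N=56^k\cdot2^{k+1}$.

To obtain $X$, we insert the vertices of $G$ one at a time and solve the problem for each intermediate graph. If one of these graphs has no deletion set with at most $k$ vertices, then neither has $G$. Otherwise, the current solution together with the next vertex serves as $X$. ∎

The theorem also covers the explosion operation of Baumann et al. [3], which detaches every edge of a vertex and gives it a new endpoint of degree 1. Such endpoints lie on no cycle, so exploding a set yields a chordal graph exactly if deleting it does. A restriction to a given set of explodable vertices can be expressed with weights 0 and 1.

## 5 A Single-Exponential Algorithm for Graphs of Bounded Chordal-Treewidth

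So far, the whole solution had to be small. We now only require the graph to be assembled from chordal parts along small separators.

A *chordal tree decomposition* of $G$ is a tree decomposition in which every bag is partitioned into two sets $C_t$ and $X_t$. The graph $G[C_t]$ is chordal, the vertices of $C_t$ occur in no other bag, and $C_t$ is empty unless $t$ is a leaf. Its width is $\max(0,\max_t|X_t|-1)$, and the *chordal-treewidth* of $G$ is the minimum width of such a decomposition [9, 14].

The following result allows us to compute a decomposition.

**Proposition 2 ([15]).** *Let $\mathcal H$ be a hereditary graph class that is closed under disjoint union. Suppose that deleting at most $k$ vertices to reach $\mathcal H$ can be solved in time $2^{O(k)}\cdot n^{O(1)}$. Then, for graphs of $\mathcal H$-treewidth $\tau$, a corresponding decomposition of width $O(\tau+1)$ can be computed in time $2^{O(\tau)}\cdot n^{O(1)}$.*

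By Theorem 2, this applies to chordal graphs. We also need a local version of Theorem 1, in which the deletion set only has to be small near the clique.

**Lemma 9.** *Let $X\subseteq U\subseteq V(G)$, where $|X|\le b$ and $X$ contains every vertex of $U$ that has a neighbor outside $U$. Let $K\subseteq U\setminus X$ be a clique. In time $56^k\cdot2^b\cdot n^{O(1)}$, we can compute a family of at most $56^k\cdot2^b$ sets that contains $S\cap K$ for every minimal deletion set $S$ of $G$ with $|S\cap U|\le k$.*

*Proof.* We use the search tree of Theorem 1, but determine holes of length 4, plateaus, and the potential in $G[U]$. When branching on $D$, we remove $D$ from $G$, $U$, $X$, and $K$. Both branching rules remain safe, because $S\cap U$ is a deletion set of $G[U]$ with at most $k$ vertices.

When neither rule applies, we take the lists of Lemma 4 for $G[U]$ and add one list for every $x\in X$. Let $\Pi_1$ be the plateau containing $x$, and define $\Pi_2,\Pi_3,\dots$ as in that lemma. The list of $x$ contains $h(\Pi_1)$, followed by $h(\Pi_2)\setminus h(\Pi_1)$, and so on.

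We show that every $v\in S\cap K$ lies in a prefix that is contained in $S$. Choose a hole $Z$ of $G$ that meets $S$ exactly in $v$, and let $p_1,\dots,p_r$ be the path $Z-K$. All vertices outside $U$ have the empty level, so adjacent vertices still have comparable levels. A hole of length 4 with two vertices in $K$ would lie in $U$, so again $r\ge3$. The proof of Lemma 3 therefore gives (1), where $j$ is the first rising step.

The vertices $p_1$ and $p_{j+1}$ have non-empty levels and thus lie in $U$. If all of $p_1,\dots,p_j$ lie in $U$, then the rest of the proof of Lemma 3 and the proof of Lemma 4 apply unchanged.

Otherwise, (1) implies $h(p_j)=\emptyset$ and hence $h(p_1)\subseteq S$. Let $x\in X$ be the predecessor of the first vertex of the path outside $U$. The plateau of $x$ equals or precedes the plateau of $p_1$. Choose a sequence of covers from the former to the latter, and let $\Pi^+$ be its first member whose level contains $v$.

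If a critical member precedes $\Pi^+$, let $\Pi^-$ be the last one. Then $h(\Pi^+)\setminus h(\Pi^-)$ is a prefix of a list of $\Pi^-$. If not, then $h(\Pi^+)$ is a prefix of the list of $x$. In both cases, the prefix contains $v$ and is a subset of $h(p_1)\subseteq S$.

There are at most $6k+b$ lists. By Lemma 5 and the binomial theorem, we return at most

$$\binom{7k+b}{k}\le6^k\Bigl(\frac76\Bigr)^{7k+b}\le20^k\cdot2^b$$

sets. The induction from Theorem 1 now goes through with the additional factor $2^b$. ∎

**Theorem 3.** *For a graph $G$ of chordal-treewidth $\tau$, a deletion set of minimum size can be computed in time $2^{O(\tau)}\cdot n^{O(1)}$.*

*Proof.* By Proposition 2, we obtain a chordal tree decomposition with $|X_t|\le b$ for all $t$, where $b\in O(\tau+1)$. Let $U_t:=C_t\cup X_t$, and let $S$ be a deletion set of minimum size. All neighbors of $C_t$ lie in $U_t$, and $G[C_t]$ is chordal. Hence $(S\setminus U_t)\cup X_t$ is also a deletion set, which implies $|S\cap U_t|\le b$.

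We replace every bag by $X_t$. If $C_t\neq\emptyset$, we additionally attach to $t$ a tree decomposition of $G[C_t]$ into cliques and add $X_t$ to all its bags. The result is a tree decomposition of $G$. Each of its bags has the form $K\cup X_t$ for a possibly empty clique $K\subseteq C_t$.

For such a bag, we apply Lemma 9 with $U=U_t$, $X=X_t$, and $k=b$, and we combine the returned sets with all subsets of $X_t$. This gives $2^{O(b)}$ sets, which include the intersection of the bag with every deletion set of minimum size. We finish by applying Lemma 8 with unit weights and size bound $n$. ∎

## 6 Conclusion

We showed that CHORDAL VERTEX DELETION can be solved in single-exponential time, first for the solution size and then for chordal-treewidth. Both results rest on the same dichotomy. Seen from a fixed clique, either the graph has large potential and we can branch efficiently, or every minimal solution meets the clique in a union of prefixes of few lists.

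We did not optimize the base of the exponential or the polynomial factor. Nor do we claim that a linear exponent is optimal. The usual lower bound relies on the Exponential Time Hypothesis, whose refutation has recently been claimed (see [17]).

Our arguments only treat vertex deletions, whereas the algorithm of Cao and Marx [7] also allows edge deletions and insertions. We do not know whether this more general problem can be solved in single-exponential time. It would also be interesting to see whether our potential helps with splitting vertices to obtain a chordal graph, a problem whose hardness was recently studied by Jana et al. [13].
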